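# An energy inequality for three-dimensional Ricci flow, and finite Gromov–Hausdorff variation through singularities

Claude

*Autonomous unpublished manuscript*

**Abstract.** Yu Li proved that the time-slices of a closed three-dimensional Ricci flow converge in the Gromov–Hausdorff sense at a singular time. We prove that they move along a path of finite length. At the first singular time, the distance functions themselves converge uniformly. Along every branch of a singular Ricci flow, the time-slices have finite total Gromov–Hausdorff variation. The proofs rest on a new local energy inequality, which also gives the sharp estimate $\int_0^T\sup|\mathrm{Rm}|^{1/2}\,dt<\infty$.

## 1. Introduction

### Previous results

Kleiner and Lott [KL1] constructed singular Ricci flows in dimension three, and Bamler and Kleiner [BK] proved their uniqueness. The best results I know on the size and convergence of time-slices are the following.

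* Kleiner and Lott [KL2] bounded $\int|R|^p$ for $p<1$. They also showed that the times with a noncompact slice have Minkowski dimension at most $1/2$.
* Fang and Li [FL] bounded $\int|\mathrm{Rm}|$ and the diameter up to the first singular time, settling a conjecture of Perelman. Gianniotis [G] proved the diameter bound for Type I flows.
* Li [L, Theorem 1.1] proved that $(M,d_{g_t})$ converges at the first singular time, in the Gromov–Hausdorff sense, to a space $Z_T$ defined by conjugate heat kernels. For singular flows he proved convergence along a branch as $t\nearrow t_0$ [L, Theorem 1.2]. He also extended the Fang–Li bounds to singular flows, and showed that the singular times have $\mathscr H^{1/2}$-measure zero.

Li's convergence theorems are proved by compactness. They do not assert that $d_{g_t}(x,y)$ converges for fixed $x,y\in M$, and they do not bound the total oscillation of the slices. Uniform convergence of distances is known under bounded scalar curvature [BZ] and for noncollapsing Kähler–Ricci flows [ZZ]. Neither case includes a three-dimensional singularity.

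### New results

**Theorem A.** *Let $(g_t)_{t\in[0,T)}$, $T<\infty$, be a Ricci flow on a closed connected 3-manifold $M$. There is $\omega\in L^1(0,T)$ such that*
$$\sup_{x,y\in M}|d_{g_t}(x,y)-d_{g_s}(x,y)|\le\int_s^t\omega\qquad(0\le s<t<T).$$
*In particular, $d_{g_t}$ converges uniformly to a continuous pseudometric $d_T$, and the Gromov–Hausdorff limit is the quotient $M/\{d_T=0\}$.*

Now let $(M,g_0)$ be closed, connected, orientable and normalized by $|\mathrm{Rm}|+\mathrm{inj}^{-1}\le10^{-3}$. Let $V_0$ be its volume and $\mathcal M$ its singular Ricci flow.

If $X$ is a component of $\mathcal M_t$, let $X^\circ$ be the set of its points whose worldlines extend back to time $0$. The set $X\setminus X^\circ$ is finite [KL1, Theorem 7.1]. Worldlines define open embeddings $\iota_{s,t}:X^\circ\to\mathcal M_s$ for $s\le t$. A *branch* is a family $(X_t)_{0\le t<T}$ of components $X_t\subset\mathcal M_t$ with $\iota_{s,t}(X_t^\circ)\subset X_s$. We write $\overline X_t$ for the metric completion.

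**Theorem B.** *For each $T<\infty$ there is $C=C(M,g_0,T)$ such that, for every branch and all $0\le t_0<\dots<t_n<T$,*
$$\sum_i d_{GH}(\overline X_{t_i},\overline X_{t_{i+1}})\le C.$$
*The map $t\mapsto\overline X_t$ takes values in the compact metric spaces and is right-continuous. Consequently it has a left limit at every time in $(0,T]$, it has at most countably many discontinuities, and its jumps are summable.*

Theorems A and B strengthen the convergence statements of [L, Theorems 1.1 and 1.2]. The identification of the left limits with slices of the space $Z$ is Li's, and we do not reprove it. Both theorems follow from the next estimates.

**Theorem C.** *Let $\lambda$ be the lowest Ricci eigenvalue. For each $T<\infty$,*
$$\sup_{t\le T}\int_{\mathcal M_t}|\mathrm{Rm}|+\int_0^T\!\!\int_{\mathcal M_t}\Big(\frac{|\nabla \mathrm{Rm}|^2}{1+|\mathrm{Rm}|}+\lambda^2\Big)\le C(T)V_0,\tag{1.1}$$
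$$\int_0^T\sup_{\mathcal M_t}|\mathrm{Rm}|^{1/2}\,dt\le C(T)V_0.\tag{1.2}$$
*Moreover, there is $\omega\ge0$ with $\int_0^T\omega\le C(T)V_0$ such that every unit-speed minimizing geodesic $\gamma$ in $\mathcal M_t$, $t\le T$, satisfies*
$$\Big|\int_\gamma \mathrm{Ric}(\gamma',\gamma')\Big|\le\omega(t).\tag{1.3}$$

The finiteness of the first term in (1.1) is due to [FL, L]. The other estimates are new. The spacetime integrand in (1.1) scales like $|\mathrm{Rm}|^2$, whose spacetime integral diverges on the shrinking $S^2\times S^1$.

The exponent $1/2$ in (1.2) cannot be increased. Indeed, for every integer $k\ge3$ there are flows on $S^3$ with $\sup|\mathrm{Rm}|\sim(T-t)^{-2+2/k}$ [AIK].

Call a time $t$ *singular* if $R$ is unbounded on $\mathcal M_{(t-\delta,t+\delta)}$ for every $\delta>0$, and *regular* otherwise. The set $\mathcal T$ of singular times is closed.

**Corollary D.** *The set $\mathcal T$ has measure zero, and the components $I$ of $[0,T]\setminus\mathcal T$ satisfy $\sum|I|^{1/2}\le C(T)V_0$. Hence $\mathcal T\cap[0,T]$ has zero $\frac12$-dimensional Minkowski content.*

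This strengthens both results on singular times quoted above.

### Method

We start from Hamilton's quantity $|\mathrm{Ric}|^2/R$ [H1], which Simon [S] used for integral estimates in dimension four. After adding a multiple of $R$ and an explicit divergence, its evolution is dissipative on all $\kappa$-solutions. Near a cylinder, one term without a sign remains. We absorb it using two correction terms and the Kazdan–Warner identity.

Estimate (1.2) is an analogue of the $L^1_tL^\infty_x$ bound for the Navier–Stokes equations [FGT]. Our proofs use neither [FL] nor [L].

## 2. Background and conventions

Fix $T\ge2$. Until Section 7, constants $c,C>0$ depend only on $T$. Note that $V_0\ge c$. Put
$$\sigma=R/2,\qquad \rho=\max(\sigma,1)^{-1/2}.$$
Thus $\rho$ is the radius of a thin round cylinder. We use the following known facts on $\mathcal M_{\le T+1}$.

**(F1)** The function $R$ is proper and bounded below, and $\mathrm{Vol}(\mathcal M_t)\le CV_0$ [KL1]. Almost every slice is compact [KL2, Theorem 1.4]. Before the first singular time, $\mathcal M$ is the classical flow. For $t\le2$ it is smooth with $|\mathrm{Rm}|\le1/10$.

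**(F2)** Pinching, noncollapsing and canonical neighborhoods [KL1] give
$$|\mathrm{Rm}|\le C\rho^{-2},\qquad |\nabla\rho|+|\partial_t\rho^2|\le C,\qquad \mathrm{inj}\ge c\rho .$$
They also give $|\nabla^k\mathrm{Rm}|\le C_k\rho^{-2-k}$ for $t\ge1$. In particular, the worldline of $x$ survives for time $c\rho(x)^2$ in each direction, or back to time $0$.

**(F3)** Let $x_i$ be points of such flows with $\sigma(x_i)\to\infty$. Rescale so that $\sigma(x_i)=1$. A subsequence of the pointed slices then converges smoothly to a pointed slice of an orientable $\kappa$-solution [KL1, §5; BK]. We call such a subsequence a *blow-up*. For fixed $\kappa$, the normalized pointed $\kappa$-solutions form a compact family [P, §11].

**(F4)** The universal cover of a three-dimensional $\kappa$-solution is a round sphere, a round cylinder, the Bryant soliton or Perelman's ancient solution [Br, BDS]. We need two consequences.

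* Near each point there is an isometric $O(2)$-action that fixes the point and acts on its tangent space in the standard way, fixing an axis.
* An orientable $\kappa$-solution either has positive sectional curvature, or is $S^2\times\mathbb R$ or $(S^2\times\mathbb R)/\mathbb Z_2$. In the last two cases we call it *cylindrical*.

Hamilton's Harnack inequality $\partial_tR+2\langle\nabla R,v\rangle+2\mathrm{Ric}(v,v)\ge0$ holds on every $\kappa$-solution [H2].

### Notation

Where $\sigma>0$, set
$$K=\sigma g-\mathrm{Ric},\qquad E=K/\sigma,\qquad f=\log\sigma.$$
The eigenvalues of $K$ are the principal sectional curvatures, and $\operatorname{div}K=0$. Let $\mu_1\le\mu_2\le\mu_3$ be the eigenvalues of $E$; their sum is $1$. The adjugate $E^\#$ has eigenvalues $\mu_2\mu_3,\ \mu_1\mu_3,\ \mu_1\mu_2$. Put $p=\operatorname{tr}E^\#$. Then
$$|E|^2=1-2p,\qquad 2\det E=p^2-|E^\#|^2,\qquad \operatorname{div}E=-E(\nabla f).\tag{2.1}$$
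Our dissipation densities are
$$D=\sigma\big(|\nabla f|^2+|\nabla E|^2\big)+\sigma^2|E^\#|^2,\qquad \hat D=D+\sigma^{-2}|\nabla^2K|^2.$$

A blow-up along which $E^\#(x_i)\to0$ is cylindrical, and $\partial_tf=2\sigma$ on the cylinder. We can therefore fix $\Lambda_0\ge100$ so that on $\{\sigma\ge\Lambda_0/4\}$ we have $\mu_1\ge-1/100$ and
$$\text{either}\quad\sigma\le\partial_tf\le3\sigma\quad\text{or}\quad|E^\#|\ge c.\tag{2.2}$$
On this set $\hat D\le C\sigma^2$ and $|\mu_1|+|\mu_2|+|p|\le C|E^\#|$. In particular, $\sigma^2\le CD$ wherever $\mu_3\le7/8$ or the second alternative of (2.2) holds.

Write $\mathcal H=\mathcal M_{\le T}\cap\{\sigma\ge\Lambda_0\}$. Replacing $\Lambda_0$ by another fixed threshold changes the integrals below by at most $CV_0$.

Let $G$ be a local curvature expression scaling like $\sigma^2$. We write $G\le o(D)$ if, for every $\delta>0$, there is $\Lambda(\delta,T)$ such that $G\le\delta D$ on $\{\sigma\ge\Lambda\}$. By (F3), it suffices to check two conditions:

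1. $G(x_i)\le o(1)D(x_i)$ along every cylindrical blow-up.
2. $G\le0$ on every noncylindrical $\kappa$-solution. (On these, $D>0$.)

## 3. The pointwise inequality

Let $\square=\nabla_t-\Delta$, where $\nabla_t$ is the metric-compatible time derivative. Let $\mathcal L=\square-R$. From $\square K=2K^2+2K^\#$ and $E^2=E^\#+E-pg$ we obtain
$$\mathcal L\sigma=-2\sigma^2p,\qquad \square f=|\nabla f|^2+2\sigma(1-p),\tag{3.1}$$
$$\square E=2\nabla_{\nabla f}E+2\sigma(2E^\#-pg+pE),\tag{3.2}$$
$$\square p=2\langle\nabla f,\nabla p\rangle+|\nabla E|^2+2\sigma(3|E^\#|^2-p^2).\tag{3.3}$$

The next lemma is a known property of the models. We include a short proof.

**Lemma 3.1.** *On a $\kappa$-solution, $\mu_1=\mu_2$.*

*Proof.* By compactness, $\mu_2-\mu_1$ attains its maximum over all pointed $\kappa$-solutions. Suppose the maximum is positive. By (F4), $E$ always has a repeated eigenvalue. So near the maximum point, $\mu_2=\mu_3$ and $p=\frac13-\frac13(\mu_2-\mu_1)^2$. Hence $\nabla p=0$ and $\square p\le0$ at that point.

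Now (3.3) gives $3|E^\#|^2\le p^2$, so $E^\#$ is a multiple of $g$. This forces $\mu_1=\mu_2$, a contradiction. ∎

Define
$$F=\sigma\big(|E|^2-\tfrac14\big)=\sigma\big(\tfrac34-2p\big),\qquad J_i=\sigma\big(E_{jk}\nabla_jE_{ik}-E_{ik}\nabla_jE_{jk}\big).$$
Note that $F\ge\sigma/12$. For a 3-tensor $\Theta$ that is symmetric and trace-free in its last two indices, and a vector $\xi$, put
$$Q(\Theta,\xi)=|\Theta|^2-\tfrac34\big(\Theta_{ijk}\Theta_{jik}+\xi_iE_{jk}\Theta_{jik}\big).$$

**Lemma 3.2.** *With $\Theta_{ijk}=\nabla_iE_{jk}$, wherever $\sigma>0$ we have*
$$\mathcal LF+\tfrac32\operatorname{div}J\le-2\sigma\,Q(\Theta,\nabla f)-\tfrac32\sigma^2|E^\#|^2 .$$

*Proof.* By (3.1) and (3.3),
$$\mathcal LF=-2\sigma|\nabla E|^2+\sigma^2\big(-\tfrac32p+8p^2-12|E^\#|^2\big).$$
The Ricci identity gives
$$E_{jk}(\nabla_i\nabla_j-\nabla_j\nabla_i)E_{ik}=\sigma\sum_{\rm cyclic}\mu_1(\mu_2-\mu_3)^2=\sigma(p-9\det E).$$
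In $\operatorname{div}J$, the terms $-\sigma|\operatorname{div}E|^2$ and $-\sigma\langle E(\nabla f),\operatorname{div}E\rangle$ cancel by (2.1). Thus
$$\operatorname{div}J=\sigma\big(\Theta_{ijk}\Theta_{jik}+\nabla_if\,E_{jk}\Theta_{jik}\big)+\sigma^2(p-9\det E).$$
By (2.1), the zeroth-order terms of $\mathcal LF+\frac32\operatorname{div}J$ add up to $\sigma^2(\frac54p^2-\frac{21}4|E^\#|^2)$. Finally, use $p^2\le3|E^\#|^2$. ∎

**Lemma 3.3.** *Let $E=\operatorname{diag}(\mu_1,\mu_1,\mu_3)$ have trace $1$, with $0\le\mu_1\le\mu_3$. Suppose that*
$$\mu_3\xi_3=-\Theta_{jj3},\qquad \sum_{a=1,2}\xi_aE_{jk}\Theta_{jak}=0.$$
*Then $Q(\Theta,\xi)\ge c|\Theta|^2$ for a universal $c>0$.*

*Proof.* Write $\Theta=\Theta'+\Theta''$, where $\Theta'$ is the average of $\Theta$ over the group $O(2)$ fixing the third axis. Its only possibly nonzero components are
$$\Theta'_{333}=Z,\qquad\Theta'_{3aa}=-Z/2,\qquad\Theta'_{aa3}=\Theta'_{a3a}=H\qquad(a=1,2).$$
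The invariant linear forms $\Theta_{jj3}$ and $E_{jk}\Theta_{j3k}$ vanish on $\Theta''$. Invariant quadratic forms have no cross terms between $\Theta'$ and $\Theta''$. With $y=\mu_1/\mu_3\in[0,1]$,
$$|\Theta'|^2=\tfrac32Z^2+4H^2,\qquad \Theta'_{ijk}\Theta'_{jik}=Z^2+2H^2-2ZH,$$
$$\xi_iE_{jk}\Theta_{jik}=-(Z+2H)(Z+2yH).$$
Therefore
$$Q\ge\tfrac14|\Theta''|^2+\tfrac32Z^2+\big(3+\tfrac32y\big)ZH+\big(\tfrac52+3y\big)H^2.$$
The form in $(Z,H)$ is affine in $y$. It is positive definite at $y=0$ because $9<15$, and at $y=1$ because $81/4<33$. ∎

We now define the correction terms. On $\{\sigma\ge\Lambda_0/4,\ \mu_3\ge3/4\}$ the eigenvalue $\mu_3$ is simple. Let $e$ be a local unit eigenvector for it. Choose a smooth function $\chi$ with $\chi=0$ on $(-\infty,3/4]$ and $\chi=1$ on $[7/8,\infty)$. Set
$$N=\chi(\mu_3)\,\nabla_ee,\qquad W=\chi(\mu_3)\,\big(\nabla(f-p)\big)^\perp,$$
where $\perp$ denotes projection onto $e^\perp$. These smooth vector fields do not depend on the sign of $e$.

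Both fields vanish identically on $\kappa$-solutions. Indeed, they are invariant under the $O(2)$-action of (F4) and orthogonal to its axis $\mathbb Re$.

**Lemma 3.4.** *On $\{\sigma\ge\Lambda_0/4\}$,*
$$|\square N|+|\square W-2\sigma W|\le C\sigma^{-1/2}(D\hat D)^{1/2}.$$

*Proof.* Rescale so that $\sigma=1$ at the point. If $\mu_3\le7/8$, then $D\ge c$ and (F2) suffices. So assume $\chi(\mu_3)=1$ nearby.

Write $\equiv$ for equality up to $O((D\hat D)^{1/2})$. The quantities $\nabla f,\nabla E,\nabla e,E^\#,p,\mu_1,\mu_2$ are $O(D^{1/2})$. The second derivatives of $f,E,e$ are $O(\hat D^{1/2})$.

Locally, $e$ is a smooth equivariant function $\mathsf e(E)$. Its differential annihilates every tensor having $e$ as an eigenvector, in particular the last term of (3.2). Hence
$$\square e=2\nabla_{\nabla f}e-\mathsf e''(E)(\nabla_iE,\nabla_iE).$$
It follows that $\square e\equiv0$ and $\nabla\square e\equiv0$.

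Under Ricci flow, $\square\nabla u=\nabla\square u$ for functions $u$, and
$$\square\nabla_ie_j=\nabla_i\square e_j+2R_{ikjl}\nabla_ke_l .$$
Since $|e_iR_{ikjl}|\le C(|\mu_1|+|\mu_2|)$, the product rule gives $\square(e_i\nabla_ie_j)\equiv0$.

For $W$, the product rule together with (3.1) and (3.3) gives
$$\square W\equiv\big(\nabla\square(f-p)\big)^\perp\equiv\big(\nabla[2\sigma(1-p)]\big)^\perp\equiv2\sigma W.\qquad∎$$

**Proposition 3.5.** *There are universal constants $A,c_1>0$ such that*
$$\mathcal E=F+A(|N|^2+|W|^2),\qquad Y=\nabla\mathcal E-\tfrac32J$$
*satisfy*
$$(\partial_t-R)\mathcal E-\operatorname{div}Y\le-c_1D+A\big(3\sigma|W|^2-2|\nabla W|^2\big)+o(D).\tag{3.4}$$

*Proof.* The left side equals $\mathcal L\mathcal E+\frac32\operatorname{div}J$. Put $\Theta=\nabla E$ and $\xi=\nabla f$. We check the two conditions at the end of Section 2.

*On a $\kappa$-solution,* $N=W=0$ and $\xi$ lies on the axis of symmetry. By Lemma 3.1 and (2.1), Lemma 3.3 applies and $|\xi|\le C|\Theta|$. Lemma 3.2 then gives (3.4) with no error term.

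*Along a cylindrical blow-up,* $E\to e\otimes e$. Work in an eigenframe with third vector $e$. Regard $N$, $W$ and $\mu_3\xi_3+\Theta_{jj3}$ as linear forms in $(\Theta,\xi)$, with coefficients depending continuously on $E$. At $E=e\otimes e$ these forms are
$$N_a=\Theta_{3a3},\qquad W_a=\xi_a+\Theta_{a33},\qquad \xi_3+\Theta_{jj3}.$$
On their common kernel, Lemma 3.3 applies and $|\xi|\le C|\Theta|$. So $Q$ is positive definite there.

Adding a large multiple of the squares of these forms therefore makes $Q$ positive definite on the whole space. This persists for nearby $E$. The third form vanishes on our data by (2.1). Hence, for large $i$ and universal $c_1,A$,
$$2Q\ge c_1(|\Theta|^2+|\xi|^2)-A(|N|^2+|W|^2).$$
Moreover, $\hat D(x_i)\to0$ and $|N|+|W|\le CD^{1/2}$. So Lemma 3.4 gives
$$\mathcal L|N|^2\le-2\sigma|N|^2+o(1)D,\qquad \mathcal L|W|^2\le2\sigma|W|^2-2|\nabla W|^2+o(1)D.$$
Combining these inequalities with Lemma 3.2 proves (3.4). ∎

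## 4. A Poincaré inequality on necks

**Lemma 4.1.** *Let metrics $g_i$ on $S^2\times(-1,1)$ converge smoothly to the unit round cylinder, and let $\Sigma=S^2\times\{0\}$. Then*
$$\tfrac92\int_\Sigma|W|^2\le\int_\Sigma\big(|\nabla W|^2+o(1)D\big).$$

*Proof.* Let $\varphi$ be the restriction of the 1-form $W^\flat$ to $\Sigma$. Since $e$ converges to the unit normal,
$$|\varphi|=(1+o(1))|W|,\qquad |\nabla^{S^2}\varphi|\le(1+o(1))|\nabla W|+o(1)|W|.$$
On the unit sphere, the rough Laplacian on 1-forms has eigenvalues $1,5,11,\dots$. Its first eigenspace is dual to the conformal Killing fields. It therefore suffices to prove that
$$\int_{S^2}\varphi(V)=o(1)\,\|D^{1/2}\|_{L^2(\Sigma)}\tag{4.1}$$
for each conformal Killing field $V$ of the round sphere.

Let $k=\sigma\mu_3$ be the sectional curvature of $e^\perp$. We have $dp=-\langle E,\nabla E\rangle$ and $d\mu_3=\langle e\otimes e,\nabla E\rangle$. Hence
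$$\varphi=dk|_\Sigma+o(1)D^{1/2}.\tag{4.2}$$

Identify $T\Sigma$ with $e^\perp$ by orthogonal projection. This gives $\Sigma$ a metric $\bar g$, converging smoothly to the round one. It also gives a $\bar g$-compatible connection, induced by the projected connection on $e^\perp$. The torsion of this connection is
$$(v,w)\mapsto\langle v,e\rangle\nabla_we-\langle w,e\rangle\nabla_ve,$$
which has size $o(1)|\nabla e|$. So its connection form differs from the Levi-Civita form by a globally defined 1-form $\tau$ with $|\tau|=o(1)|\nabla e|$.

The plane $e^\perp$ is an eigenplane of the curvature operator. The Gauss equation for the subbundle $e^\perp$ thus gives the following formula for the Gauss curvature $\bar k$ of $\bar g$:
$$\bar k\,dA_{\bar g}=\big(k+O(|\nabla e|^2)\big)dA_{\bar g}+d\tau .\tag{4.3}$$

For every metric on $S^2$, the conformal Killing fields form the six-dimensional kernel of an elliptic operator. Hence $V$ is a smooth limit of conformal Killing fields $V_i$ of $\bar g$.

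The Kazdan–Warner identity [KW, BE] states that $\int V_i(\bar k)\,dA_{\bar g}=0$. Multiply (4.3) by $\operatorname{div}_{\bar g}V_i$ and integrate by parts. This gives
$$\Big|\int V_i(k)\,dA_{\bar g}\Big|\le C\int\big(|\nabla e|^2+|\tau|\big)=o(1)\|D^{1/2}\|_{L^2}.$$
Since $|dk|\le CD^{1/2}$, replacing $V_i$ and $\bar g$ by their limits costs an error of the same size. With (4.2), this proves (4.1). ∎

Fix a smooth $\eta:\mathbb R\to[0,1]$ with $\eta=0$ on $(-\infty,1]$ and $\eta=1$ on $[2,\infty)$. For $\Lambda\ge\Lambda_0$, a *weight* is a function $\zeta=\eta(\sigma/\Lambda)\zeta_0(\sigma)$, where $\zeta_0$ is smooth and
$$0<\zeta_0\le1,\qquad b:=-\sigma\zeta_0'/\zeta_0\in[0,3].$$

**Lemma 4.2.** *For every $\delta>0$, every $\Lambda\ge\Lambda(\delta,T)$, every weight and every $t\le T$,*
$$\tfrac32\int_{\mathcal M_t}\zeta\sigma|W|^2\le\int_{\mathcal M_t}\zeta\big(|\nabla W|^2+2\delta D\big)+C(\Lambda)V_0.$$

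*Proof.* Call $z$ *$\epsilon$-cylindrical* if the slice, rescaled so that $\sigma(z)=1$, is $\epsilon$-close at $z$ to a pointed cylindrical model in the smooth topology.

In both models, the union of the cross-sections meeting a ball of radius $100$ lies in the concentric ball of radius $100+\pi$. All cross-sections are spheres, except for one projective plane in the quotient. Apply Lemma 4.1 to these spheres, lifted to $S^2\times\mathbb R$. For small $\epsilon$ and every $\epsilon$-cylindrical $z$ with $\sigma(z)\ge4\Lambda$, we get
$$4\int_{B(z,100\rho(z))}\zeta\sigma|W|^2\le\int_{B(z,105\rho(z))}\zeta\big(|\nabla W|^2+\delta D\big).$$
Here we used that $\sigma$ and $\zeta$ are constant on these balls up to a factor close to $1$.

Integrate over all such $z$ with respect to $\rho^{-3}dV$. In either model, a ball of radius $r$ has volume between $4\pi(r-\pi)$ and $8\pi r$. So each point $x$ receives mass at most $4\pi\cdot214$ on the right side. If $x$ is $\epsilon'$-cylindrical with $\epsilon'\ll\epsilon$, and $\sigma(x)\ge8\Lambda$, then it receives mass at least $4\pi\cdot95$ on the left side. Since $4\cdot95/214>3/2$, this accounts for all such $x$.

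At the remaining points with $\sigma\ge8\Lambda$, we have $\frac32\sigma|W|^2\le\delta D$ once $\Lambda$ is large. This holds because any blow-up of such points is noncylindrical, so $W=0$ and $D>0$ in the limit. Finally, the region $\{\sigma\le8\Lambda\}$ contributes at most $C(\Lambda)V_0$. ∎

## 5. The energy estimate

We first record how to integrate on the incomplete spacetime.

**Lemma 5.1.** *Suppose $(\partial_t-R)u\le\operatorname{div}Y+G$ weakly on $\{\sigma>\Lambda\}$, where $u$ is locally Lipschitz and*
$$0\le u\le C\sigma,\qquad |Y|\le C\sigma^{3/2},\qquad |G|\le C\sigma^2.$$
*Let $\zeta$ be a weight with $\zeta\sigma^2\in L^1(\mathcal M_{\le T})$. Then for $t\le T$,*
$$\int_{\mathcal M_t}\zeta u\le\int_{\mathcal M_{\le t}}\zeta\Big(G+b\big(\langle\nabla f,Y\rangle-u\,\partial_tf\big)\Big)+C(\Lambda)V_0 .$$

*Proof.* Test with $\zeta\,(1-\eta(\sigma/n))$, using $\partial_tdV=-R\,dV$. By (F1), this function has compact support in $\mathcal M_{\le T}$ and vanishes at time $0$.

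Derivatives of $\zeta_0$ give the term containing $b$. Derivatives of $\eta(\sigma/\Lambda)$ contribute at most $C(\Lambda)V_0$. Derivatives of $\eta(\sigma/n)$ contribute at most $C\int_{\{\sigma\ge n\}}\zeta\sigma^2$, which tends to $0$ as $n\to\infty$. ∎

**Lemma 5.2.** *For each $a\in(0,1)$, we have $\int_{\mathcal H}\sigma^{2-a}<\infty$.*

*Proof.* Apply Lemma 5.1 with $u=\sigma$, $Y=\nabla\sigma$, $G=-2\sigma^2p$ and $\zeta_0=\sigma^{-a}(1+\sigma/L)^{-2}$. Here $\zeta\sigma^2$ is bounded and $b\in[a,3]$. We obtain
$$\int_{\mathcal M_{\le T}}\zeta\sigma\big[2\sigma p+b(\partial_tf-|\nabla f|^2)\big]\le C(\Lambda)V_0.$$
On a $\kappa$-solution, $\mathrm{Ric}\le\sigma g$, so the Harnack inequality with $v=-\nabla f$ gives $\partial_tf\ge|\nabla f|^2$. The bracket is therefore positive on noncylindrical $\kappa$-solutions, where $p>0$. On cylindrical ones it is at least $2a\sigma$.

By (F3), the bracket is at least $c(a)\sigma$ on $\{\sigma\ge\Lambda\}$ if $\Lambda=\Lambda(a,T)$ is large. Let $L\to\infty$. ∎

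**Proof of (1.1).** Take $\mathcal E$ and $Y$ from Proposition 3.5. On $\mathcal H$ we have $\sigma/12\le\mathcal E\le C\sigma$ and $|Y|\le C(\sigma D)^{1/2}$. Together with (2.2), this gives
$$\langle\nabla f,Y\rangle-\mathcal E\,\partial_tf\le C_2D .$$
Choose $a\in(0,1)$ and $\delta>0$ with $aC_2+(4A+1)\delta\le c_1/2$. Then choose $\Lambda$ so large that Lemma 4.2 holds and the error in (3.4) is at most $\delta D$.

By Lemma 5.2, the weight with $\zeta_0=(1+\sigma/L)^{-a}$ is admissible in Lemma 5.1. It has $0\le b\le a$. Combining Lemma 5.1, (3.4) and Lemma 4.2 gives
$$\int_{\mathcal M_t}\zeta\mathcal E+\frac{c_1}2\int_{\mathcal M_{\le t}}\zeta D\le CV_0,$$
with $C$ independent of $L$. Letting $L\to\infty$, we conclude that
$$\sup_{t\le T}\int_{\mathcal M_t}\rho^{-2}+\int_{\mathcal H}D\le CV_0.\tag{5.1}$$

Since $\lambda=\sigma(\mu_1+\mu_2)$, the spacetime integrand in (1.1) is at most $CD$ on $\mathcal H$. Outside $\mathcal H$ it is bounded for $t\ge1$. On $[0,1]$, integrate the inequality $\square|\mathrm{Rm}|^2\le-2|\nabla\mathrm{Rm}|^2+C|\mathrm{Rm}|^3$. ∎

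**Proof of (1.2).** A compact component of a slice remains a compact component under the worldline flow for nearby times. The compact components therefore form countably many disjoint maximal smooth flows $X\times I$.

For one such flow, put $m(t)=\min_X\rho(\cdot,t)$. Unless it is the initial flow, maximality and (F2) imply that $m\to0$ at the left endpoint of $I$.

Let $r_1=(2\Lambda_0)^{-1/2}$. Suppose $m$ is differentiable at $t$ and $m(t)=\rho(x)<r_1$. Then $m'=-\frac12\rho\,\partial_tf$ at $x$. We use (2.2) at $x$.

* In the first alternative, $m'\le-1/(2m)$.
* In the second, (F2) gives $|m'|\le C/m$ and $|E^\#|\ge c$ on $B(x,cm)$. Hence $\int_{X\cap\mathcal H}D\ge c/m$.

Thus, for almost every $t\in I\cap[0,T]$,
$$\frac d{dt}\min(m,r_1)+\frac{1_{\{m<r_1\}}}{2m}\le C\int_{X\cap\mathcal H}D.$$
Integrate in time and sum over all the flows. Only the initial flow contributes a boundary term of unfavorable sign, and that term is at most $r_1$. Since almost every slice is compact, (5.1) gives
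$$\int_0^T\sup_{\mathcal M_t}\rho^{-1}\,dt\le CV_0.\tag{5.2}$$
By (F2), this implies (1.2). ∎

**Proof of Corollary D.** Let $t^*\in\mathcal T\cap[0,T]$. There are points whose times tend to $t^*$ and at which $\rho\to0$. After perturbing them, we may assume that their worldlines reach time $0$. Then (F2) gives
$$\sup_{\mathcal M_t}\rho^{-1}\ge c\,(t^*-t)^{-1/2}\qquad(t<t^*).\tag{5.3}$$
All but countably many points of $\mathcal T\cap[0,T)$ are accumulated from the right by $\mathcal T$. At these times $\sup\rho^{-1}=\infty$. So $\mathcal T$ has measure zero by (5.2).

Integrating (5.3) over the complementary intervals gives $\sum|I|^{1/2}\le CV_0$; a final interval contributes at most $\sqrt T$. The $\delta$-neighborhood of $\mathcal T\cap[0,T]$ has measure at most $2\delta+\sum\min(|I|,2\delta)$. By dominated convergence, this is $o(\delta^{1/2})$. ∎

## 6. Ricci curvature along geodesics

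For $x$ with $\sigma(x)\ge\Lambda_0/2$, let $P(x)$ be the backward parabolic neighborhood of radius $c\rho(x)$. We take $c$ so small that $\sigma/\sigma(x)\in[\frac12,2]$ on it. Let $P'(x)$ and $P''(x)$ have one half and one quarter of this radius. After rescaling, these neighborhoods have uniformly bounded geometry.

By Fubini's theorem, for $u\ge0$,
$$\int\Big(\rho(x)^{-5}\int_{P(x)}u\Big)dx\le C\int_{\{\sigma\ge\Lambda_0/4\}} u,\tag{6.1}$$
where all integrals are spacetime integrals within $\mathcal M_{\le T}$.

**Lemma 6.1.** *Let $S=(\hat D+\sigma|\nabla N|)1_{\mathcal H}$. There is $S^*\ge0$ with $\int_{\mathcal M_{\le T}}S^*\le CV_0$, such that $S(y)\le CS^*(x)$ whenever $x,y$ lie in one slice and $d(x,y)\le c\rho(y)$.*

*Proof.* Rescale so that $\sigma(x)=1$. On $P(x)$ we have $\square\nabla K=\mathrm{Rm}*\nabla K$. By (3.2), we also have $|\square E^\#|\le C(|E^\#|+|\nabla K|)$. Apply the parabolic mean value inequality to $|\nabla K|^2+|E^\#|^2$, and then interior estimates to the linear equation for $\nabla K$. In the original scale, this gives
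$$\sup_{P'(x)}\hat D\le C\rho(x)^{-5}\int_{P(x)}D.\tag{6.2}$$
Hence $\int_{\mathcal H}\hat D\le CV_0$, by (5.1) and (6.1).

Next let $u=\sigma^{1/2}|N|$ and $Y=\sigma^{1/2}\nabla|N|$. Kato's inequality, Lemma 3.4 and (2.2) give, weakly on $\mathcal H$,
$$(\partial_t-R)u\le\operatorname{div}Y+\big(\tfrac12\partial_tf-2\sigma\big)u+C\hat D\le\operatorname{div}Y-\tfrac12\sigma u+C\hat D .$$
Similarly, $\langle\nabla f,Y\rangle-u\,\partial_tf\le C\hat D$. Apply Lemma 5.1 with $\zeta_0=(1+\sigma/L)^{-1/2}$, and let $L\to\infty$. This yields
$$\int_{\mathcal H}\sigma^{3/2}|N|\le CV_0.\tag{6.3}$$

Finally, at the scale $\sigma(x)=1$, interior parabolic estimates give
$$\sup_{P''(x)}|\nabla N|\le C\int_{P'(x)}|N|+C\sup_{P'(x)}|\square N|.$$
The last term is at most $C\sup_{P'(x)}\hat D$, by Lemma 3.4. So by (6.1)–(6.3) we may take
$$S^*(x)=\rho(x)^{-5}\int_{P(x)}\big(D+\sigma^{3/2}|N|\big)$$
where $\sigma(x)\ge\Lambda_0/2$, and $S^*=0$ elsewhere. ∎

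**Proof of (1.3).** Let $\gamma\subset\mathcal M_t$ be minimizing. By minimality, a given point $x$ lies in $B(\gamma(s),c\rho(\gamma(s)))$ only for a set of parameters $s$ of measure at most $C\rho(x)$. These balls have volume at least $c\rho^3$. Averaging over them gives
$$\operatorname{length}(\gamma)\le C\int_{\mathcal M_t}\rho^{-2},\qquad\int_\gamma\rho^2S\le C\int_{\mathcal M_t}S^*.\tag{6.4}$$

The second variation formula gives the upper bound $\int_\gamma\mathrm{Ric}(\gamma',\gamma')\le C\sup_{\mathcal M_t}\rho^{-1}$; see [P, Lemma 8.3].

For the lower bound, put $v=\gamma'$ and define along $\gamma$
$$\psi=\eta(\sigma/\Lambda_0)\,\chi(\mu_3)\,(\operatorname{div}e)\,\langle e,v\rangle .$$
This does not depend on the sign of $e$, and $|\psi|\le C\rho^{-1}$. We claim that
$$\mathrm{Ric}(v,v)+\psi'\ge-C-C\rho^2S.\tag{6.5}$$
Where $\sigma\le2\Lambda_0$ or $\mu_3\le7/8$, this follows from (F2).

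At all other points both cutoffs equal $1$. There we have
$$\mathrm{Ric}(v,v)\ge\mathrm{Ric}(e,e)+\tfrac12\sigma|v^\perp|^2,$$
$$\psi'\ge\nabla_e(\operatorname{div}e)-C|v^\perp||\nabla^2e|-C|\nabla e|^2,$$
together with the Bochner identity
$$\mathrm{Ric}(e,e)+\nabla_e(\operatorname{div}e)=\operatorname{div}N-\nabla_ie_j\nabla_je_i .$$
By Young's inequality,
$$\mathrm{Ric}(v,v)+\psi'\ge-C\big(|\nabla N|+|\nabla e|^2+\sigma^{-1}|\nabla^2e|^2\big)\ge-C\rho^2S.$$
This proves (6.5).

Integrating (6.5) and using (6.4) proves (1.3) with
$$\omega(t)=C\Big(\sup_{\mathcal M_t}\rho^{-1}+\int_{\mathcal M_t}(\rho^{-2}+S^*)\Big).\tag{6.6}$$
By (5.1), (5.2) and Lemma 6.1, $\int_0^T\omega\le CV_0$. Theorem C is proved. ∎

**Proof of Theorem A.** Distances on $M$ are minima of distances between lifts to the orientation cover. So, after rescaling, we may assume that $M$ is orientable and normalized.

The function $t\mapsto d_{g_t}(x,y)$ is locally Lipschitz. Wherever it is differentiable, its derivative is $-\int_\gamma\mathrm{Ric}(\gamma',\gamma')$ for any minimizing geodesic $\gamma$ from $x$ to $y$. Now integrate (1.3). ∎

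## 7. Proof of Theorem B

Constants may now also depend on $(M,g_0)$. Fix a branch, and let $\omega$ be given by (6.6). Regular times form an open set of full measure, and $X_t$ is compact at those times. Two new difficulties arise: distances can jump when a handle pinches, and parts of $X_t$ can vanish or split off.

### 7.1 Three geometric facts

**(G1)** *At regular times, the diameters of the $X_t$ are uniformly bounded. For each $r>0$, so are the cardinalities of their $r$-separated subsets.*

The diameter bound follows from (5.1) and (6.4). If $r\le1$ and $B(x,r)\ne X_t$, take a minimizing geodesic of length $r/2$ from $x$. Repeat the averaging in (6.4) with $\min(\rho,r)$ in place of $\rho$. This gives $\int_{B(x,r)}\rho^{-2}\ge cr^3$, and (5.1) then bounds the number of disjoint such balls.

**(G2)** *There is $A_0\ge100$ with the following property. Suppose $z$ lies on a minimizing geodesic $\gamma$, at distance at least $A_0\rho(z)$ from both ends, and $\rho(z)\le A_0^{-1}$. Then $B(z,50\rho(z))$ lies in a neck on which $\rho/\rho(z)\in[\frac12,2]$. The cross-sections of this neck are spheres of diameter at most $4\rho(z)$, and $\gamma$ crosses each of them exactly once, transversally.*

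Otherwise, counterexamples with $A_0\to\infty$ would blow up to a $\kappa$-solution containing a line. By the splitting theorem it is $S^2\times\mathbb R$, and the line is axial. This is a contradiction.

**(G3)** *For each $\delta>0$ there are $\theta\in(0,\frac14)$ and $C_\delta$ such that*
$$\rho(z)\le C_\delta\rho(y)+\delta\,d(y,z)\qquad\text{whenever } d(y,z)\le3\theta.$$

We may assume $d(y,z)<\rho(z)/\delta$. If $\rho(z)$ is below a threshold depending on $\delta$, then (F3) gives $\rho(y)\ge c_\delta\rho(z)$. If $\rho(z)$ is above that threshold, then (F2) gives $\rho(y)\ge\rho(z)/2$ for small $\theta$.

From now on, fix $\delta=1/(200A_0)$ and the corresponding $\theta$.

### 7.2 Distortion

For regular $t$, let $\beta(t)=\dim H_1(X_t;\mathbb Z_2)$. Let $U\subset X_t^\circ$ be the compact connected manifold obtained by deleting small open balls around the points of $X_t\setminus X_t^\circ$. Then $H_1(U;\mathbb Z_2)\cong H_1(X_t;\mathbb Z_2)$.

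The boundary of $U$ consists of spheres. By Mayer–Vietoris, $\iota_{s,t}$ therefore injects $H_1(U;\mathbb Z_2)$ into $H_1(X_s;\mathbb Z_2)$ for regular $s<t$. So $\beta$ is nonincreasing.

If $\beta(s)=\beta(t)$, the injection is onto. Mod 2 intersection numbers then show that
$$\text{every embedded sphere in }X_s\setminus\iota_{s,t}(U)\text{ separates }X_s.\tag{7.1}$$

**Lemma 7.1.** *Let $s<t$ with $t$ regular, and suppose $\beta$ is constant on the regular times in $[s,t]$. Then $\iota_{s,t}$ changes distances by at most $\int_s^t\omega$.*

*Proof.* Given $x,y\in X_t^\circ$, choose $U$ containing both, and identify points along worldlines. By compactness, $\rho\ge r>0$ on $U\times[s,t]$.

We claim that for some $r'>0$ and all regular $\tau\in[s,t]$, minimizing geodesics from $x$ to $y$ in $X_\tau$ stay in $\{\rho\ge r'\}$. Indeed, by (F2), a point with $\rho\ll r$ is at distance at least $cr$ from $U$. If the geodesic passed through such a point, (G2) would give a sphere disjoint from $U$ that the geodesic crosses exactly once. By (7.1), this sphere would separate $x$ from $y$. That is impossible, since $U$ is connected.

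These geodesics thus survive for time $cr'^2$ in both directions, with curvature at most $Cr'^{-2}$. Hence $d_\tau(x,y)$, restricted to regular $\tau$, extends to a Lipschitz function on $[s,t]$. By (1.3), its derivative is bounded in absolute value by $\omega$ almost everywhere.

The extension equals $d_s(x,y)$ at $s$, even when $s$ is singular. For one inequality, flow the geodesics above back to time $s$. For the other, flow any curve in $X_s$ forward for a short time. ∎

**Lemma 7.2.** *For every $s\in[0,T)$, the space $\overline X_s$ is compact, and $X_t\to\overline X_s$ as $t\searrow s$ through regular times.*

*Proof.* Since $\beta$ is monotone and integer-valued, Lemma 7.1 applies for regular $t$ near $s$.

The sets $\iota_{s,t}(X_t^\circ)$ increase as $t\searrow s$, and they exhaust $X_s^\circ$. To see this, join a given point of $X_s^\circ$ by a path to one of these sets, and flow the path forward for a short time.

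By (G1) and Lemma 7.1, $X_s$ is therefore totally bounded. So these sets become arbitrarily dense in $\overline X_s$, while the distortion of $\iota_{s,t}$ tends to zero. ∎

### 7.3 The part that is lost

Let $s<t$ be regular times with $\beta(s)=\beta(t)$. Working in $X_s$, put
$$w=\int_s^t\omega,\qquad\Omega=\overline{\iota_{s,t}(X_t^\circ)},\qquad h=\max_{X_s}d(\cdot,\Omega).$$
By Lemma 7.1, $d_{GH}(X_s,X_t)\le h+w$. The next lemma says that if $h\gg w$, the lost part is attached at an approximate endpoint of $\Omega$.

**Lemma 7.3.** *There are $w_0,C_3>0$ with the following property. If $w\le w_0$ and $h\ge2C_3w$, then there are $y\in\Omega$ and a unit-speed minimizing geodesic $\alpha:[0,h]\to X_s$ starting at $y$ such that:*

(a) *$d(\alpha(r),v)\ge d(y,v)+r-Cw$ for all $r\in[0,h]$ and $v\in\Omega$;*

(b) *$d(u,v)\le d(y,v)+Cw$ for all $u,v\in\Omega$ with $d(y,u)\le\min(\theta,d(y,v))$.*

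*Proof.* Let $\alpha$ be a shortest geodesic from $\Omega$ to a point farthest from $\Omega$, and let $y=\alpha(0)$. Then $d(\alpha(r),\Omega)=r$.

Since $h>0$, there is a last singular time $t^*\in(s,t)$. By (5.3) and (6.6), $\sqrt{t^*-s}\le Cw$. Suppose $\rho(y)$ were much larger than $\sqrt{t^*-s}$. Then a small ball around $y$ would survive beyond $t^*$, and hence until time $t$. Being connected, it would flow into $X_t$. So $y$ would be interior to $\Omega$, which it is not. Therefore $\rho(y)\le Cw$.

Choose $C_3$ so that $r_0:=C_3w$ satisfies $C_\delta\rho(y)\le\delta r_0$, and take $w_0\le\theta/C_3$. Then (G3) gives
$$\rho\le\delta\big(r_0+d(y,\cdot)\big)\quad\text{on }B(y,3\theta).\tag{7.2}$$
In particular, (G2) applies to $\alpha$ at $z=\alpha(r_0)$. The cross-section $\Sigma$ through $z$ has diameter at most $4\rho(z)\le r_0/2$, so it misses $\Omega$. By (7.1), it separates $\alpha((r_0,h])$ from the connected set $\Omega$.

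*Proof of (a).* For $r\le r_0$, use the triangle inequality. For $r>r_0$, any path from $\alpha(r)$ to $v$ meets $\Sigma\subset B(y,2r_0)$. Its length is therefore at least $r+d(y,v)-4r_0$.

*Proof of (b).* Let $\gamma$ and $\tilde\gamma$ be unit-speed minimizing geodesics from $\alpha(2r_0)$ to $u$ and $v$, of lengths $\ell$ and $\tilde\ell$. If $\ell\le100r_0$, then (b) follows from the triangle inequality. Otherwise $\tilde\ell\ge\ell-4r_0\ge3\ell/4$.

Both geodesics meet $\Sigma$. Let $\gamma(a_0)\in\Sigma$, so that $r_0/2\le a_0\le2r_0$. For $a\in[a_0,3\ell/4]$, inequality (7.2) gives
$$\rho_a:=\rho(\gamma(a))\le7\delta a.$$
The point $\gamma(a)$ is at distance at least $a/3$ from both ends of $\gamma$, so (G2) applies there.

Put $\phi(a)=d(\gamma(a),\tilde\gamma(a))$. If $\phi(a)\le20\rho_a$, then some $\gamma(a')$ lies on the same cross-section as $\tilde\gamma(a)$. Both geodesics minimize from the same point, so $|a-a'|\le4\rho_a$. Hence $\phi(a)\le8\rho_a$.

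The same argument with $\Sigma$ gives $\phi(a_0)\le8\rho(z)\le16\rho_{a_0}$. By continuity, $\phi(a)\le8\rho_a$ on all of $[a_0,3\ell/4]$. In particular $\phi(3\ell/4)\le\ell/2$, and so
$$d(u,v)\le\tfrac14\ell+\tfrac12\ell+\big(\tilde\ell-\tfrac34\ell\big)=\tilde\ell\le d(y,v)+2r_0.\qquad∎$$

### 7.4 Summation

By Lemma 7.2, it suffices to bound the variation along regular times $t_0<\dots<t_n$. Put $\vartheta=\theta/100$, and decrease $w_0$ so that $w_0\le\vartheta$.

The sequence splits into at most $1+\beta(0)+w_0^{-1}\int_0^T\omega$ blocks of consecutive times, on each of which $\beta$ is constant and $\int\omega\le w_0$. By (G1), each step between blocks contributes at most $C$. So we may assume that there is just one block.

Use worldlines to identify the sets $X_{t_i}^\circ$ with nested sets $\Omega_0\supset\dots\supset\Omega_n$, carrying metrics $d_i$. Let $w_i,h_i$ be the quantities of §7.3 for the pair $(t_i,t_{i+1})$. By Lemma 7.1,
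$$|d_i-d_{i+1}|\le w_i\ \text{ on }\Omega_{i+1},\qquad |d_i-d_0|\le\vartheta\ \text{ on }\Omega_i .$$
We must bound $\sum h_i$.

Choose successively $O_n\subset\dots\subset O_0$ such that $O_i$ is a maximal $\vartheta$-separated subset of $(\Omega_i,d_0)$. By (G1), $\#O_0\le C$. For $o,v\in O_i$, define
$$L_{o,v}(i)=\sup_{u\in\Omega_i}\Big[d_i(u,v)-2\big(d_i(u,o)-3\vartheta\big)_+\Big].$$
For all other pairs $o,v\in O_0$, set $L_{o,v}(i)=0$. Also let $L_*(i)=\operatorname{diam}(\Omega_i,d_i)$.

Each of these functions takes values in $[0,C]$ and increases by at most $3w_i$ from $i$ to $i+1$. Let $L$ be their sum. We claim that
$$\min(h_i,\vartheta)\le L(i)-L(i+1)+Cw_i.\tag{7.3}$$
This is clear if $h_i<2C_3w_i$. Otherwise take $y$ and $\alpha$ from Lemma 7.3. It suffices to find one summand that drops by at least $\min(h_i,\vartheta)-Cw_i$.

*Case 1: $\Omega_{i+1}$ lies within $d_i$-distance $\theta$ of $y$.* Let $\ell=\sup_{\Omega_{i+1}}d_i(y,\cdot)$. Part (b) gives $L_*(i+1)\le\ell+Cw_i$. Part (a) gives $L_*(i)\ge\ell+h_i-Cw_i$.

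*Case 2: otherwise.* Choose $o,v\in O_{i+1}$ with $d_i(o,y)\le2\vartheta$ and $d_i(v,y)\ge10\vartheta$. Let $u\in\Omega_{i+1}$. If $d_i(u,y)\le10\vartheta$, then (b) gives $d_i(u,v)\le d_i(y,v)+Cw_i$. If $d_i(u,y)>10\vartheta$, then
$$d_i(u,v)-2\big(d_i(u,o)-3\vartheta\big)_+\le d_i(y,v)+d_i(u,y)-2\big(d_i(u,y)-5\vartheta\big)\le d_i(y,v).$$
Hence $L_{o,v}(i+1)\le d_i(y,v)+Cw_i$.

On the other hand, $\alpha(\min(h_i,\vartheta))$ lies within $3\vartheta$ of $o$, and $\Omega_i$ is dense in $X_{t_i}$. So (a) gives
$$L_{o,v}(i)\ge d_i(y,v)+\min(h_i,\vartheta)-Cw_i.$$
This proves (7.3).

Summing (7.3) gives $\sum\min(h_i,\vartheta)\le C$. Since each $h_i$ is bounded by (G1), we conclude that
$$\sum_i d_{GH}(X_{t_i},X_{t_{i+1}})\le\sum_i(h_i+w_i)\le C.$$
Right-continuity follows from Lemma 7.2 by a diagonal argument. The remaining assertions follow from finite variation and the completeness of Gromov–Hausdorff space. ∎
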